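# The small ball constants of fractional processes of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa_\lambda$ be the sup-norm small ball constant of the Riemann–Liouville process of order $\lambda>0$. It gives the limit in Chung's law of the iterated logarithm for fractional Brownian motion and its weighted integrals. We prove that, up to absolute constant factors and for all $\lambda>0$,
$$\kappa_\lambda\asymp(1+\lambda)\Big(\frac{\sqrt{2/\pi}}{\lambda}\Big)^{1/\lambda}\exp\Big\{-\frac A2\lambda^{-1/3}\Big\},$$
where $-A$ is the largest zero of the Airy function. We also show that $\lambda\log(\pi\kappa_\lambda/\lambda)$ is convex, non-increasing and continuously differentiable. Its derivative at the Brownian point $\lambda=1/2$ is computed, and its limit at infinity is expressed through the volume of the set of bounded trigonometric polynomials. As an application, Pickands' constants of small index are found up to a bounded factor, and the expected maximum of fractional Brownian motion is found to second order as $H\to0$.

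## 1 Introduction and main results

Let $B_H$ be a fractional Brownian motion of index $H\in(0,1)$, let $B=B_{1/2}$, and let
$$W_\lambda(t)=\frac1{\Gamma(\lambda+1/2)}\int_0^t(t-s)^{\lambda-1/2}\,dB(s),\qquad\lambda>0,$$
be the Riemann–Liouville process. Li and Linde [15] proved that there are constants $0<\kappa_\lambda<\infty$ such that
$$\lim_{\epsilon\to0}\epsilon^{1/\lambda}\log\mathsf P\Big(\sup_{0\le t\le1}|W_\lambda(t)|\le\epsilon\Big)=-\kappa_\lambda,\tag{1.1}$$
$$\lim_{\epsilon\to0}\epsilon^{1/H}\log\mathsf P\Big(\sup_{0\le t\le1}|B_H(t)|\le a_H\epsilon\Big)=-\kappa_H,\qquad a_H^2=\Gamma(2H+1)\sin\pi H.\tag{1.2}$$
Shao [25] obtained (1.2) independently.

These constants are the unknown part of Chung-type laws. Put $J_\alpha w(t)=\int_0^ts^{-\alpha}w(s)\,ds$, $J_{m,\boldsymbol\alpha}=J_{\alpha_m}\circ\cdots\circ J_{\alpha_1}$ and $\tau=H+m$. Extending results of Khoshnevisan and Shi [12] and of Dunker, Li and Linde [9], Zhang [27, Theorem 1.1] showed that
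$$\liminf_{T\to\infty}\frac{(\log\log T)^\tau}{T^{\tau-\alpha}}\sup_{0\le t\le T}\frac{|J_{m,\boldsymbol\alpha}(B_H)(t)|}{t^{\alpha-\alpha_1-\cdots-\alpha_m}}=a_H\Big(\frac{\kappa_\tau}{1-\alpha/\tau}\Big)^\tau\quad a.s.\tag{1.3}$$
whenever $m\ge0$, $\alpha<\tau$ and $\alpha_1+\cdots+\alpha_i<H+i$ for $i\le m$.

Apart from $\kappa_{1/2}=\pi^2/8$, little is known about the size of $\kappa_\lambda$. For small $H$, Shao's upper and lower bounds for $a_H^{1/H}\kappa_H$ have the form $(c/\sqrt H)^{1/H}$ with two different constants $c$ (see [17, 25]). Their ratio is therefore exponentially large in $1/H$. Chen and Li [5] bounded $\kappa_{m+1/2}$ by comparison with the $L^2$-norm, and obtained in particular $0.375\le\kappa_{3/2}\le1.277$. A numerical computation of Burkhardt [4] corresponds to $\kappa_{3/2}\approx0.6952$.

This paper studies $\kappa_\lambda$ as a function of $\lambda$ on the whole half-line. We write $f\asymp g$ if $f/g$ lies between two positive absolute constants. Let $-A=-2.3381\ldots$ be the largest zero of the Airy function $\mathrm{Ai}$.

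**Theorem 1.1.** *For all $\lambda>0$,*
$$\kappa_\lambda\asymp(1+\lambda)\Big(\frac{\sqrt{2/\pi}}{\lambda}\Big)^{1/\lambda}\exp\Big\{-\frac A2\lambda^{-1/3}\Big\}.\tag{1.4}$$

To describe the shape of the function, define
$$\Phi(\lambda)=\lambda\log\frac{\pi\kappa_\lambda}\lambda,\qquad\text{so that}\qquad\kappa_\lambda^\lambda=\Big(\frac\lambda\pi\Big)^\lambda e^{\Phi(\lambda)}.$$
Let $K_n$ be the set of $(p_k,q_k)_{k\le n}\in\mathbb R^{2n}$ such that $|\sum_{k=1}^n(p_k\cos kt+q_k\sin kt)|\le1$ for all $t$. Put $v_n=\frac n2\operatorname{vol}(K_n)^{1/n}$.

**Theorem 1.2.**

(i) *The functions $\kappa_\lambda$ and $\Phi(\lambda)$ are convex on $(0,\infty)$.*

(ii) *The limit $v=\lim v_n$ exists and $0<v\le2$. The function $\Phi$ is non-increasing, and $\Phi(\lambda)\to\frac12\log(e/v)$ as $\lambda\to\infty$. In particular,*
$$\kappa_\lambda=\frac\lambda\pi+\frac1{2\pi}\log\frac ev+o(1),\qquad\lambda\to\infty.$$

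(iii) *The function $\kappa_\lambda$ is continuously differentiable on $(0,\infty)$, and*
$$\frac{d\kappa_\lambda}{d\lambda}\Big|_{\lambda=1/2}=-16\sum_{j=1}^\infty\frac{j^2}{(4j^2-1)^2}\log\frac{\pi^2(4j^2-1)}8\approx-5.353.\tag{1.5}$$

**Remark 1.1.** Since $\Phi(1/2)=\frac12\log(\pi^3/4)$, part (ii) gives
$$\frac\lambda\pi\Big(\frac e2\Big)^{1/(2\lambda)}\le\kappa_\lambda\le\frac\lambda\pi\Big(\frac{\pi^3}4\Big)^{1/(2\lambda)},\qquad\lambda\ge\frac12.$$
For example, $0.528<\kappa_{3/2}<0.945$. For $\lambda\le1/2$ the right-hand side is a lower bound instead. Finding $v$ is the periodic form of the volume problem in Shannon's treatment of the band-limited channel with a peak power constraint [23].

Substituting the two theorems in (1.3), and using $a_H^2=\pi H(1+O(H))$, we obtain the following corollary.

**Corollary 1.1.** (i) *The almost sure value of $\liminf_{T\to\infty}(T^{-1}\log\log T)^H\sup_{t\le T}|B_H(t)|$ is*
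$$\sqrt{\frac2H}-\frac A{\sqrt2}H^{1/6}+O(H^{1/2}),\qquad H\to0.$$

(ii) *For $\tau\ge1/2$ the limit in (1.3) equals*
$$\theta_\tau\,a_H\Big(\frac{\tau^2}{\pi(\tau-\alpha)}\Big)^\tau,$$
*where $\theta_\tau=e^{\Phi(\tau)}$ is log-convex and non-increasing, $1.16<\theta_\tau<2.79$, and $\theta_\tau\to\sqrt{e/v}$ as $\tau\to\infty$.*

The estimate behind Theorem 1.1 also applies to upper tails. Pickands' constant [21] is
$$\mathcal H_\beta=\lim_{T\to\infty}\frac1T\,\mathsf E\exp\Big\{\sup_{0\le t\le T}\big(\sqrt2B_{\beta/2}(t)-t^\beta\big)\Big\}.$$
Shao [24] bounded it above and below by expressions of the form $(c\beta)^{1/\beta}$. Harper [11] disproved the conjecture $\mathcal H_\beta=1/\Gamma(1/\beta)$ by showing that $(\Gamma(1/\beta)\mathcal H_\beta)^\beta\ge1.15$ for small $\beta$. Borovkov, Mishura, Novikov and Zhitlukhin [3] showed that $\mathsf E\sup_{[0,1]}B_H$ has order $H^{-1/2}$.

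**Theorem 1.3.** *For all sufficiently small $\beta>0$,*
$$\mathcal H_\beta\asymp\beta^{-2/3}\Big(\frac{e^3\beta}2\Big)^{1/\beta}\exp\Big\{-A\Big(\frac2\beta\Big)^{1/3}\Big\}.\tag{1.6}$$
*In particular, $(\Gamma(1/\beta)\mathcal H_\beta)^\beta\to e^2/2$ as $\beta\to0$. Moreover,*
$$\mathsf E\sup_{0\le t\le1}B_H(t)=\sqrt{\frac2H}-\frac A{\sqrt2}H^{1/6}+O(H^{1/2}),\qquad H\to0.\tag{1.7}$$

We do not obtain a closed formula for $\kappa_\lambda$, the value of $v$, or the limits of the ratios in (1.4) and (1.6) at zero.

For small $\lambda$, fractional Brownian motion resembles a branching Brownian motion whose variance decreases slowly. For branching models of this kind, the cube-root correction to the maximum was found by Fang and Zeitouni [10]. Its Airy constant was identified by Maillard and Zeitouni [18] and Mallein [19]. We do not use their theorems. Instead, self-similarity makes our problem homogeneous in the scale variable. The tail of the maximum can then be compared with sub- and supersolutions of one ordinary differential equation of F-KPP type, in the spirit of McKean [20].

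Theorem 1.2 rests on the B-inequality of Cordero-Erausquin, Fradelizi and Maurey [6], which Latała and Oleszkiewicz [13] applied to small ball estimates. Formal expansions around $H=1/2$ for related constants appear in the physics literature, for example in [7].

Section 2 contains the estimate for the maximum. Theorems 1.1 and 1.2 are proved in Section 3, and Theorem 1.3 in Section 4.

## 2 The maximum of a stationary process of small index

In this section $0<\lambda\le\lambda_0$, where $\lambda_0\le1/4$ is a sufficiently small absolute constant. The letters $c,C$ denote positive absolute constants.

We use a cone construction as in [1, 26]. Let $\mathcal N$ be a Gaussian white noise on $\mathbb R^2$ with control measure $e^u\,du\,dr$, and let $\chi_t(u,r)=\mathbb 1\{|r-t|\le e^{-u}/2\}$. Put
$$Y_u(t)=\int_{[0,u]\times\mathbb R}e^{-\lambda u'}\chi_t(u',r)\,\mathcal N(du',dr),\qquad Y=Y_\infty,\qquad M=\sup_{0\le t\le1}Y(t).$$
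By Kolmogorov's criterion we may take $Y_u(t)$ continuous on $[0,\infty]\times\mathbb R$.

For fixed $t$ we have $dY_u(t)=e^{-\lambda u}\,db_u(t)$, where $b(t)$ is a standard Brownian motion in $u$. These Brownian motions satisfy
$$d\langle b(t),b(s)\rangle_u=(1-e^u|t-s|)_+\,du.\tag{2.1}$$
Hence $Y$ is stationary. Its covariance $\rho(h)$ vanishes for $h\ge1$, and
$$\rho(h)=\int_0^\infty e^{-2\lambda u}(1-e^uh)_+\,du=\frac1{2\lambda}\Big(1-\frac{h^{2\lambda}-2\lambda h}{1-2\lambda}\Big),\qquad0\le h\le1.\tag{2.2}$$

For a level $x$, the rescaled distance $Z_u=e^{\lambda u}(x-Y_u(t))$ is a diffusion starting at $x$, with generator
$$\mathcal L=\tfrac12\partial_z^2+\lambda z\,\partial_z.$$
The equation $\mathcal L\phi+\phi=0$ is solved by parabolic cylinder functions. We need the following classical facts.

**Lemma 2.1** ([8, §§12.9, 12.10(vii), 12.11(iii)]). *Let $D=D_{1/\lambda-1}$ be the solution of $D''(s)=(s^2/4+1/2-1/\lambda)D(s)$ with $D(s)\sim s^{1/\lambda-1}e^{-s^2/4}$ as $s\to\infty$. Let $\sqrt{2\lambda}\,z_\lambda$ be its largest zero. Then*
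$$z_\lambda=\frac{\sqrt2}\lambda-\frac A{\sqrt2}\lambda^{-1/3}+O(1),\qquad D'(\sqrt{2\lambda}\,z_\lambda)\asymp\lambda^{1/6}(e\lambda)^{-1/(2\lambda)}.\tag{2.3}$$

In the notation of [8], $D=U(-\mu^2/2,\cdot)$ with $\mu^2=2/\lambda-1$. The largest zero is $\sqrt2\mu\big(1-2^{-1/3}A\mu^{-4/3}+O(\mu^{-8/3})\big)$. The derivative there has order $\mu^{2/3}(2e)^{-\mu^2/4}\mu^{(\mu^2-1)/2}$. These two statements give (2.3).

Define
$$w(z)=\frac{D(\sqrt{2\lambda}\,z)}{\sqrt{2\lambda}\,D'(\sqrt{2\lambda}\,z_\lambda)},\qquad\phi(z)=e^{-\lambda(z^2-z_\lambda^2)/2}\,w(z).\tag{2.4}$$
Then $w(z_\lambda)=0$, $w'(z_\lambda)=1$ and $w''=Qw$, where $Q(z)=\lambda^2z^2+\lambda-2$. Direct differentiation gives $\mathcal L\phi+\phi=0$.

By (2.3), $Q$ is negative and $O(\lambda^{2/3})$ on $[z_\lambda-1,z_\lambda+1]$. To the right of $z_\lambda$ the function $w$ is positive. It is concave until $Q$ changes sign, and after that it is convex and tends to $0$, so it decreases. It follows that
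$$|w(z_\lambda+y)|\le|y|\quad(y\ge-1),\qquad w(z_\lambda\pm1)\to\pm1\quad(\lambda\to0).\tag{2.5}$$
Since $1\le\lambda z_\lambda\le\sqrt2$, we obtain
$$\phi(z_\lambda+1)\ge c,\qquad0\le\phi(z_\lambda+y)\le ye^{-y}\quad(y\ge0).\tag{2.6}$$

**Proposition 2.1.** *We have $\mathsf P(M\ge z_\lambda)\ge c$, and*
$$c\,\phi(x)\le\mathsf P(M\ge x),\qquad\mathsf P(M>x)\le C\phi(x)\qquad\text{for all }x\ge z_\lambda+1.$$

**Proof.** *Step 1: the upper bound.* For $u\ge0$ and $t\in[0,1)$, let $I_u(t)$ be the dyadic interval containing $t$ whose length lies in $(e^{-u}/8,e^{-u}/4]$. Take independent Brownian motions $b^I$, one for each dyadic interval $I$, and put
$$G_u(t)=\int_0^ue^{-\lambda u'}\,db^{I_{u'}(t)}_{u'}.$$
Then $G_\infty(t)$ has the same variance $1/(2\lambda)$ as $Y(t)$.

Two points at distance $h$ can lie in the same interval only while $h\le e^{-u}/4$. Also $4^{2\lambda}\ge(1-2\lambda)^{-1}$ for $\lambda\le1/4$. Hence, by (2.2),
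$$\mathsf E\,G_\infty(t)G_\infty(t+h)\le\frac1{2\lambda}\big(1-(4h)^{2\lambda}\big)_+\le\rho(h).$$
Slepian's inequality gives $\mathsf P(\max_SY>x)\le\mathsf P(\max_SG_\infty>x)$ for every finite set $S\subset[0,1)$.

Let $\sigma(t)$ be the time at which $e^{\lambda u}(x-G_u(t))$ first reaches $z_\lambda+1$. If $G_\infty(t)>x$, this process tends to $-\infty$, so $\sigma(t)<\infty$. All points of $I_{\sigma(t)}(t)$ then have the same hitting time, and therefore
$$\int_0^18e^{\sigma(s)}\mathbb 1\{\sigma(s)<\infty\}\,ds\ge1.$$
Up to the hitting time, $e^u\phi(Z_u)$ is a positive local martingale. Consequently
$$\mathsf P\big(\max_SG_\infty>x\big)\le8\,\mathsf E[e^\sigma;\sigma<\infty]\le\frac{8\phi(x)}{\phi(z_\lambda+1)}.$$
Let $S$ increase to a dense set and use (2.6). This proves the upper bound.

*Step 2: a subsolution.* Put $p=1/(2\lambda)\ge2$ and
$$\eta(z)=(z/z_\lambda)^p\,e^{-\lambda(z^2-z_\lambda^2)},\qquad z\ge z_\lambda-1.$$
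For any smooth $f$ we have $\mathcal L(e^{-\lambda z^2}f)=e^{-\lambda z^2}(\frac12f''-\lambda zf'-\lambda f)$. Hence
$$\mathcal L\eta+\eta\ge(1-\lambda p-\lambda)\eta\ge\eta/4.$$
The function $\eta$ is decreasing, and $\eta(z_\lambda-1)\le e^{2\lambda z_\lambda}\le e^3$.

By (2.5), at $z=z_\lambda+y$ we have $\phi^2/\eta\le y^2(1+y/z_\lambda)^{-p}$. This is bounded for $-1\le y\le0$. It is also bounded for $y\ge0$, because
$$(1+y/z_\lambda)^p\ge\Big(1+\frac{py}{2z_\lambda}\Big)^2\ge\Big(\frac y6\Big)^2.$$
Thus $(\phi+\eta/10)^2\le C\eta$. For a small absolute constant $c_0>0$, the function $g=c_0(\phi+\eta/10)$ therefore satisfies
$$\mathcal Lg+g\ge\frac{c_0\eta}{40}\ge g^2\qquad\text{on }[z_\lambda-1,\infty).\tag{2.7}$$

We have $g>0$ on $[z_\lambda,\infty)$. On the other hand $g(z_\lambda-1)<0$, since $\phi(z_\lambda-1)\to-e^{\sqrt2}<-4$ and $\eta/10<2.1$. Let $a\in(z_\lambda-1,z_\lambda)$ be the largest zero of $g$. On $(a,\infty)$ put $V=(\mathcal Lg+g)/g$. By (2.7), $V\ge g>0$ there.

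*Step 3: the lower bound.* Fix $x\ge z_\lambda$. Let $Z_u(t)=e^{\lambda u}(x-Y_u(t))$, and let $\sigma(t)$ now denote its hitting time of $a$. Define
$$\Lambda_u(t)=\int_0^uV(Z_{u'}(t))\,du',\qquad m_u(t)=e^{u-\Lambda_u(t)}\,g(Z_u(t))\,\mathbb 1\{u<\sigma(t)\}.$$
By Itô's formula, $m(t)$ is a local martingale before $\sigma(t)$. It tends to $0$ at $\sigma(t)$ and is bounded by $e^u\sup g$. So it is a martingale with mean $g(x)$.

Omit $t$ from the notation for a moment. For $u<\sigma$,
$$e^{-u}m_u^2=e^{-\Lambda_u}g(Z_u)m_u\le e^{-\Lambda_u}V(Z_u)m_u.$$
The process $e^{-\Lambda_u}m_u+\int_0^ue^{-\Lambda}V(Z)m\,du'$ is a nonnegative local martingale starting at $g(x)$. It follows that
$$\int_0^\infty e^{-u}\,\mathsf Em_u^2\,du\le g(x).\tag{2.8}$$

Consider the martingale $\mathcal M_u=\int_0^1m_u(t)\,dt$. If $|t-s|=e^{-\ell}$, then by (2.1) the martingales $m(t)$ and $m(s)$ are orthogonal after time $\ell$. Hence, by the Cauchy–Schwarz inequality,
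$$\mathsf E\,m_u(t)m_u(s)=\mathsf E\,m_{u\wedge\ell}(t)m_{u\wedge\ell}(s)\le\mathsf Em_\ell^2.$$
Integrating over $t,s$ and using (2.8), we get $\mathsf E\mathcal M_u^2\le2g(x)$. Thus $\mathcal M_u$ converges almost surely and in $L^2$, and
$$\mathsf P(\mathcal M_\infty>0)\ge\frac{(\mathsf E\mathcal M_\infty)^2}{\mathsf E\mathcal M_\infty^2}\ge\frac{g(x)}2.$$

Suppose that $M<x$. Since $Y_u\to Y$ uniformly on $[0,1]$, there is a random $\delta>0$ such that $Z_u(t)\ge\delta e^{\lambda u}$ for all $t\in[0,1]$ and all large $u$. The function $g$ has Gaussian decay at infinity, so
$$\mathcal M_u\le e^u\sup_{z\ge\delta e^{\lambda u}}g(z)\to0.$$
We conclude that $\mathsf P(M\ge x)\ge g(x)/2$. Finally, $g(x)\ge c_0\phi(x)$ and $g(z_\lambda)=c_0/10$. $\Box$

To pass from $Y$ to fractional Brownian motion, we add the scales $u<0$.

**Lemma 2.2.** *Let $\gamma_\lambda=(\lambda(1-2\lambda))^{-1/2}$. There is a centered Gaussian process $U$, independent of $Y$, such that $\gamma_\lambda B_\lambda\overset{d}{=}Y-Y(0)+U$. Moreover,*
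$$\mathsf P\Big(\sup_{[0,T]}|U|\le1\Big)\ge ce^{-\pi^2T}\quad(T>0),\qquad\mathsf E\sup_{[0,1]}U\le C.$$

**Proof.** Put $U(t)=\int_{u<0}e^{-\lambda u}(\chi_t-\chi_0)\,d\mathcal N$. An increment of $Y+U$ over an interval of length $h$ has variance
$$2\int_{\mathbb R}e^{-2\lambda u}\min(1,e^uh)\,du=\gamma_\lambda^2h^{2\lambda}.$$
This proves the representation. The process $U$ has stationary increments, with spectral density
$$\int_{-\infty}^0e^{(1-2\lambda)u}\,\frac{4\sin^2(\xi e^{-u}/2)}{2\pi\xi^2}\,du\le\frac8{2\pi\xi^2}.$$
Hence $\sqrt8B$ is, in law, the sum of $U$ and an independent centered Gaussian process. The two estimates follow from the inequalities of Anderson and Jensen. $\Box$

## 3 Small ball probabilities

Besides Anderson's inequality, we use the following results. Here $\|\cdot\|$ is the sup-norm.

**Lemma 3.1.**

(a) (Royen [22]) *For a centered Gaussian measure $\mu$ and closed symmetric convex sets $K,L$, we have $\mu(K\cap L)\ge\mu(K)\mu(L)$.*

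(b) (Cordero-Erausquin, Fradelizi and Maurey [6]) *If $\mu$ is the standard Gaussian measure on $\mathbb R^n$ and $K$ is symmetric and convex, then $(t_1,\ldots,t_n)\mapsto\mu(\operatorname{diag}(e^{t_1},\ldots,e^{t_n})K)$ is log-concave.*

(c) (Li [14, Theorem 1.2]) *Let $X,Z$ be jointly Gaussian and centered. If $\epsilon^a\log\mathsf P(\|X\|\le\epsilon)\to-\kappa\in(-\infty,0)$ and $\epsilon^a\log\mathsf P(\|Z\|\le\epsilon)\to0$, then $\epsilon^a\log\mathsf P(\|X+Z\|\le\epsilon)\to-\kappa$.*

(d) (Li and Linde [16, Theorem 1.2]) *If the unit ball of the reproducing kernel space of a centered Gaussian element $Z$ has $\epsilon$-entropy $O(\epsilon^{-a})$ with $0<a<2$, then $-\log\mathsf P(\|Z\|\le\epsilon)=O(\epsilon^{-2a/(2-a)})$.*

For a continuous centered stationary Gaussian process $R$, part (a) and Markov's inequality give
$$\mathsf P\Big(\sup_{[0,T]}|R|\le\delta\Big)\ge\mathsf P\Big(\sup_{[0,1]}|R|\le\delta\Big)^{\lceil T\rceil}\ge\Big(1-\delta^{-1}\mathsf E\sup_{[0,1]}|R|\Big)_+^{\lceil T\rceil}.\tag{3.1}$$

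### 3.1 Convexity

Let $T\ge1$ and $\omega_k=2\pi k/T$, and let $\xi_k,\xi_k'$ be independent standard normal variables. For a sequence $h=(h_k)$ define the $T$-periodic process
$$X^h(t)=\sqrt{\frac2T}\sum_{k\ge1}e^{h_k}(\xi_k\cos\omega_kt+\xi_k'\sin\omega_kt).$$
We only use sequences with $e^{h_k}=O(k^{-1/2-\delta})$ for some $\delta>0$, so the series converges uniformly almost surely. Put $\nu=\lambda+1/2$, $h^\lambda_k=-\nu\log\omega_k$ and $X_{\lambda,T}=X^{h^\lambda}$.

The next lemma is a comparison of periodic and Riemann–Liouville integrals, of the kind used in [2].

**Lemma 3.2.** *For all $\lambda>0$ and $r>0$,*
$$\lim_{T\to\infty}-\frac1T\log\mathsf P(\|X_{\lambda,T}\|\le r)=\kappa_\lambda r^{-1/\lambda}.$$

**Proof.** Since $X_{\lambda,T}(Tt)=T^\lambda X_{\lambda,1}(t)$, it suffices to prove (1.1) for $X_{\lambda,1}$.

Let $\zeta(\cdot,x)$ be the Hurwitz zeta function. By Hurwitz's formula, the $1$-periodic function equal to $\zeta(1-\nu,x)/\Gamma(\nu)$ on $(0,1)$ has Fourier coefficients $(2\pi ik)^{-\nu}$ for $k\ne0$, and mean zero. Its convolution with $dB$ over $[0,1]$ therefore has the law of $X_{\lambda,1}$. Using $\zeta(1-\nu,x)=x^{\nu-1}+\zeta(1-\nu,x+1)$, we can write this convolution as $W_\lambda+Z$, where
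$$Z(t)=\frac1{\Gamma(\nu)}\int_0^1\big[(1+t-s)^{\nu-1}+\zeta(1-\nu,2+t-s)\big]\,dB(s),\qquad0\le t\le1.$$

Let $\lambda'=\min(\lambda,1/2)$. By the Cauchy–Schwarz inequality, every $f$ in the unit ball of the reproducing kernel space of $Z$ satisfies
$$|f|\le C_0,\qquad|f^{(j)}(t)|\le C_jt^{\lambda'-j}\quad(j\ge1),$$
with constants depending on $\lambda$. Such an $f$ is constant up to $O(\epsilon)$ on $[0,\epsilon^{1/\lambda'}]$. The rest of $[0,1]$ is covered by $O(\log1/\epsilon)$ intervals $[2^{-i-1},2^{-i}]$. On each of them, after rescaling, $f$ lies in a fixed ball of $C^j$, whose $\epsilon$-entropy is $O(\epsilon^{-1/j})$.

The entropy of the whole unit ball is thus $O(\epsilon^{-a})$ for every $a>0$. Parts (d) and (c) of Lemma 3.1 complete the proof. $\Box$

It is convenient to integrate over the constant term. Put
$$F_T(h)=-\frac1T\log\int_{\mathbb R}\mathsf P(\|x+X^h\|\le1)\,dx.$$
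The process $X^h$ has average zero over a period, so only $|x|\le1$ contributes. By Anderson's inequality the integral is at most $2\mathsf P(\|X^h\|\le1)$. It is at least $2\delta\,\mathsf P(\|X^h\|\le1-\delta)$ for every $0<\delta<1$. Lemma 3.2 therefore gives, for every real $y$,
$$F_T(h^\lambda+y)\to\kappa_\lambda e^{y/\lambda},\qquad T\to\infty.\tag{3.2}$$

**Proof of Theorem 1.2 (i).** We first show that $F_T$ is convex. Truncate the series, and replace $x$ by $s\xi_0$, where $\xi_0$ is another independent standard normal variable. By Lemma 3.1 (b), $\mathsf P(\|s\xi_0+X^h\|\le1)$ is log-concave in $h$. Multiply by $\sqrt{2\pi}\,s$ and let $s\to\infty$. This gives log-concavity of the integral in the definition of $F_T$ for the truncated series. That integral equals $\mathsf E(2-\max X^h+\min X^h)_+$, so the truncation can be removed by dominated convergence.

The map $(\lambda,y)\mapsto h^\lambda+y$ is affine. By (3.2), $\kappa_\lambda e^{y/\lambda}$ is jointly convex in $(\lambda,y)$. Taking $y=0$ shows that $\kappa_\lambda$ is convex. Partial minimization preserves convexity, and
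$$\inf_y\big(\pi\kappa_\lambda e^{y/\lambda}-y\big)=\lambda+\Phi(\lambda).\tag{3.3}$$
Hence $\Phi$ is convex. $\Box$

### 3.2 Processes of large order

**Proof of Theorem 1.2 (ii).** Take $T=2\pi n$, so that $\omega_k=k/n$. Write $X_{\lambda,T}=P+R$, where $P$ consists of the terms with $k\le n$. The coefficients of $P$ have variances $\sigma_k^2=(\pi n)^{-1}(n/k)^{2\nu}$, so their joint density at the origin is $(n/2)^n(n!/n^n)^{2\nu}$.

On $rK_n$ we have $\sum(p_k^2+q_k^2)\le2r^2$, and $\sigma_k^{-2}\le\pi n$. Hence
$$e^{-\pi nr^2}\le\frac{\mathsf P(\|P\|\le r)}{(v_nr^2)^n\,(n!/n^n)^{2\nu}}\le1.\tag{3.4}$$

By Anderson's inequality, $\mathsf P(\|X_{\lambda,T}\|\le r)\le\mathsf P(\|P\|\le r)$. Put $r=e^{-y}$ and apply Lemma 3.2 and Stirling's formula. We get
$$\pi\kappa_\lambda e^{y/\lambda}\ge y+\nu-\tfrac12\log\liminf v_n.$$
By (3.3),
$$\Phi(\lambda)\ge\frac12\log\frac e{\liminf v_n}\qquad\text{for all }\lambda>0.\tag{3.5}$$
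In particular, $\liminf v_n>0$.

Evaluation at $2n+1$ equally spaced points is a similarity of ratio $\sqrt{(2n+1)/2}$. It maps $K_n$ into the section of $[-1,1]^{2n+1}$ by the hyperplane $\sum x_j=0$. This section has volume at most $\sqrt{2n+1}\,4^n$, as one sees by projecting it on a coordinate hyperplane. Thus $\limsup v_n\le2$.

For the reverse of (3.5), let $\lambda\ge2$. Comparison with integrals gives $\mathsf ER(t)^2\le1/(2\pi\lambda)$ and $\mathsf ER'(t)^2\le1/(2\pi(\lambda-1))$. Hence $\mathsf E\sup_{[0,1]}|R|\le C\lambda^{-1/2}$. Fix $r=e^{-y}$ and $0<\delta<1$. By independence,
$$\mathsf P(\|X_{\lambda,T}\|\le r)\ge\mathsf P(\|P\|\le(1-\delta)r)\,\mathsf P(\|R\|\le\delta r).$$
Apply (3.4) to the first factor and (3.1) to the second, and let $n\to\infty$. For large $\lambda$,
$$\pi\kappa_\lambda e^{y/\lambda}-y\le\nu-\frac12\log\limsup v_n-\log(1-\delta)+\frac{\pi r^2}2-\pi\log\Big(1-\frac C{\delta r\sqrt\lambda}\Big).$$
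Use (3.3), let $\lambda\to\infty$, and then let $r,\delta\to0$. We obtain
$$\limsup_{\lambda\to\infty}\Phi(\lambda)\le\frac12\log\frac e{\limsup v_n}.$$
Together with (3.5), this shows that $v$ exists and that $\Phi(\lambda)\to\frac12\log(e/v)$. A convex function with a finite limit at infinity is non-increasing. The expansion of $\kappa_\lambda=(\lambda/\pi)e^{\Phi(\lambda)/\lambda}$ follows. $\Box$

### 3.3 Differentiability and the Brownian point

**Proof of Theorem 1.2 (iii).** Fix $\lambda$ and write $h=h^\lambda$. Then $h^{\lambda+s}=h+sd$ with $d_k=-\log\omega_k$. For $\Omega\ge1$ split $d=d'+d''$, where $d'_k=d_k\mathbb 1\{\omega_k\le\Omega\}$.

*Low frequencies.* Let $\mathsf E^*$ denote expectation under the probability measure proportional to $\mathbb 1\{\|x+X^h\|\le1\}\,dx\,d\mathsf P$. Put $\mu_k=\frac12\mathsf E^*(\xi_k^2+\xi_k'^2)$. Under this measure, the density of $\xi_k$ or $\xi_k'$ is the standard normal density times an even log-concave function. Hence $0\le\mu_k\le1$.

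Changing variables in finitely many coordinates gives
$$e^{-T[F_T(h+sd')-F_T(h)]}=\mathsf E^*\prod_{\omega_k\le\Omega}\exp\Big\{-2sd_k-\tfrac12(e^{-2sd_k}-1)(\xi_k^2+\xi_k'^2)\Big\}.$$
By Jensen's inequality, for $|s|\le1/4$,
$$F_T(h+sd')-F_T(h)\le sG_{T,\Omega}+C_\Omega s^2,\qquad G_{T,\Omega}=-\frac2T\sum_{\omega_k\le\Omega}(1-\mu_k)\log\omega_k.\tag{3.6}$$
Here $C_\Omega$ does not depend on $T$, since the Riemann sums of $(\omega^{1/2}+\omega^{-1/2})\log^2\omega$ over $(0,\Omega]$ are bounded. In the same way, $G_{T,\Omega}$ is bounded in $T$.

*High frequencies.* We claim that there are numbers $\varepsilon(\Omega)\ge0$ with
$$\limsup_{T\to\infty}\big[F_T(h\pm\tfrac\lambda2d'')-F_T(h)\big]\le\varepsilon(\Omega),\qquad\varepsilon(\Omega)\to0\quad(\Omega\to\infty).\tag{3.7}$$
With the plus sign the variances decrease, and the difference is nonpositive by Anderson's inequality.

With the minus sign the process equals $X^h+R$ in law, where $R$ is independent of $X^h$ and stationary. It contains only frequencies $\omega_k>\Omega$, with coefficient variances at most $(2/T)\omega_k^{-1-\lambda}$. With constants depending only on $\lambda$,
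$$\mathsf ER(t)^2\le C_\lambda\Omega^{-\lambda},\qquad\mathsf E(R(t)-R(t'))^2\le C_\lambda\Omega^{-\lambda/2}|t-t'|^{\min(\lambda/2,2)}.$$
By Dudley's bound, $\mathsf E\sup_{[0,1]}|R|\to0$ as $\Omega\to\infty$, uniformly in $T$. Now require $\|R\|\le\delta$ and $\|x+X^h\|\le1-\delta$. By (3.1) and (3.2), the upper limit in (3.7) is at most $\kappa_\lambda\big((1-\delta)^{-1/\lambda}-1\big)+o(1)$ as $\Omega\to\infty$. Since $\delta$ is arbitrary, (3.7) follows.

*Differentiability.* For small $s\ne0$ put $\theta=2|s|/\lambda$. Then
$$h+sd=(1-\theta)\Big(h+\frac s{1-\theta}d'\Big)+\theta\Big(h+\operatorname{sgn}(s)\frac\lambda2d''\Big).$$
Let $G_\Omega$ be a limit point of $G_{T,\Omega}$ as $T\to\infty$. Convexity of $F_T$, with (3.2), (3.6) and (3.7), gives
$$\kappa_{\lambda+s}-\kappa_\lambda\le sG_\Omega+2C_\Omega s^2+\frac{2|s|}\lambda\varepsilon(\Omega).$$
The one-sided derivatives of the convex function $\kappa$ at $\lambda$ therefore satisfy
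$$G_\Omega-\frac{2\varepsilon(\Omega)}\lambda\le\kappa'_-\le\kappa'_+\le G_\Omega+\frac{2\varepsilon(\Omega)}\lambda.$$
So $\kappa$ is differentiable at $\lambda$, with derivative $\lim_{\Omega\to\infty}G_\Omega$. A differentiable convex function is continuously differentiable.

*The case $\lambda=1/2$.* Now $X^h$ is a Brownian bridge on $[0,T]$ minus its average. Under $dx\,d\mathsf P$, the path $x+X^h$ is thus a Brownian loop whose starting point has Lebesgue distribution. Let $S=-\frac12\partial_x^2$ on $(-1,1)$, with Dirichlet boundary conditions. Under $\mathsf E^*$ the path is stationary, with covariance
$$C_T(t)=\frac{\operatorname{Tr}\big(x\,e^{-tS}\,x\,e^{-(T-t)S}\big)}{\operatorname{Tr}e^{-TS}},\qquad0\le t\le T,$$
and $\mu_k=2\omega_k^2\int_0^{T/2}C_T(t)\cos\omega_kt\,dt$.

The ground state of $S$ is $\cos(\pi x/2)$. Multiplication by $x$ couples it only to the odd eigenfunctions $\sin j\pi x$. The eigenvalue gaps and matrix elements are
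$$g_j=\frac{\pi^2}8(4j^2-1),\qquad x_j=\int_{-1}^1x\cos\frac{\pi x}2\,\sin j\pi x\,dx=\frac{(-1)^{j+1}32j}{\pi^2(4j^2-1)^2}.$$
Expanding the traces in eigenfunctions gives
$$C_T(t)=\sum_{j\ge1}x_j^2e^{-g_jt}+O(e^{-cT}),\qquad\text{uniformly for }0\le t\le T/2.$$
The numbers $f_j=2g_jx_j^2=256j^2/\big(\pi^2(4j^2-1)^3\big)$ sum to $1$. Therefore, uniformly for $\omega_k\le\Omega$,
$$1-\mu_k=\sum_{j\ge1}\frac{f_jg_j^2}{\omega_k^2+g_j^2}+o(1).$$
Insert this in (3.6), and let $T\to\infty$ and then $\Omega\to\infty$. Since $\int_0^\infty g^2(\omega^2+g^2)^{-1}\log\omega\,d\omega=\frac\pi2g\log g$, the derivative at $1/2$ equals $-\frac12\sum_jf_jg_j\log g_j$. As $f_jg_j=32j^2/(4j^2-1)^2$, this is (1.5). $\Box$

### 3.4 Processes of small order

**Proof of Theorem 1.1.** On $[\lambda_0,\infty)$ the right-hand side of (1.4) has order $\lambda$. So does $\kappa_\lambda$, because $0<\Phi(\lambda)\le\Phi(\lambda_0)$ there by Theorem 1.2 (ii).

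Let $\lambda\le\lambda_0$. By (1.2) and self-similarity,
$$\psi(x):=\lim_{T\to\infty}-\frac1T\log\mathsf P\Big(\sup_{[0,T]}|\gamma_\lambda B_\lambda|\le x\Big)=\kappa_\lambda\Big(\frac{a_\lambda\gamma_\lambda}x\Big)^{1/\lambda}.\tag{3.8}$$

By Proposition 2.1, (2.6) and symmetry, there is an absolute constant $C_1$ such that $\mathsf P(\sup_{[0,1]}|Y|\le z_\lambda+C_1)\ge1/2$. For integer $T$, Lemma 2.2 and Lemma 3.1 (a) give
$$\mathsf P\Big(\sup_{[0,T]}|\gamma_\lambda B_\lambda|\le z_\lambda+C_1+2\Big)\ge ce^{-\pi^2T}\,\mathsf P(|Y(0)|\le1)\,2^{-T}.$$
Hence
$$\psi(z_\lambda+C_1+2)\le\pi^2+\log2.\tag{3.9}$$

For a lower bound on $\psi$, first remove $U$ by Anderson's inequality. The restrictions of $Y$ to the intervals $[2j,2j+1]$, $j\ge1$, are independent of each other and of $Y(0)$. Condition on $Y(0)$ and apply Anderson's inequality on each of these intervals. By Proposition 2.1,
$$\mathsf P\Big(\sup_{[0,2n+1]}|\gamma_\lambda B_\lambda|\le z_\lambda-1\Big)\le\mathsf P\Big(\sup_{[0,1]}|Y|\le z_\lambda-1\Big)^n\le(1-c)^n.$$
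Thus
$$\psi(z_\lambda-1)\ge c/2.\tag{3.10}$$

Since $\lambda z_\lambda\asymp1$, changing $x$ by a bounded amount near $z_\lambda$ changes $x^{1/\lambda}$ by a bounded factor. Also $(a_\lambda\gamma_\lambda)^2=\pi(1+O(\lambda))$. By (3.8)–(3.10),
$$\kappa_\lambda\asymp\big(z_\lambda/\sqrt\pi\big)^{1/\lambda}.$$
Finally, (2.3) gives
$$\frac1\lambda\log z_\lambda=\frac1\lambda\log\frac{\sqrt2}\lambda-\frac A2\lambda^{-1/3}+O(1).$$
This proves (1.4). $\Box$

## 4 An application to Pickands' constants and the expected maximum

Proposition 2.1 holds at all levels $x\ge z_\lambda+1$, with constants independent of $\lambda$. We can therefore let $x\to\infty$ with $\lambda$ fixed.

**Proof of Theorem 1.3.** Let $\beta=2\lambda$ with $\lambda\le\lambda_0$. By (2.2), the process $\sqrt{2\lambda}\,Y$ has variance one. Its correlation is less than one away from the origin, and equals $1-(1-\beta)^{-1}|h|^\beta+o(|h|^\beta)$ near the origin. Pickands' theorem [21] states that then
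$$\mathsf P(\sqrt{2\lambda}\,M>s)\sim\frac{(1-\beta)^{-1/\beta}}{\sqrt{2\pi}}\,\mathcal H_\beta\,s^{1/\lambda-1}e^{-s^2/2},\qquad s\to\infty.$$
On the other hand, by (2.4),
$$\phi\big(s/\sqrt{2\lambda}\big)\sim\frac{e^{\lambda z_\lambda^2/2}}{\sqrt{2\lambda}\,D'(\sqrt{2\lambda}\,z_\lambda)}\,s^{1/\lambda-1}e^{-s^2/2}.$$
We have $(1-\beta)^{-1/\beta}\asymp1$, and $\lambda z_\lambda^2/2=1/\lambda-A\lambda^{-1/3}+O(1)$. Proposition 2.1 and (2.3) now give
$$\mathcal H_\beta\asymp\frac{e^{\lambda z_\lambda^2/2}}{\sqrt\lambda\,D'(\sqrt{2\lambda}\,z_\lambda)}\asymp\lambda^{-2/3}(e^3\lambda)^{1/(2\lambda)}\exp\{-A\lambda^{-1/3}\}.$$
This is (1.6). The limit $e^2/2$ follows from Stirling's formula.

For (1.7), let $F(x)=\mathsf P(M\le x)$. This function is log-concave, because Gaussian measures are log-concave and $M$ is a convex functional of the path. By Proposition 2.1 and (2.6),
$$1-F(z_\lambda+y)\le Cye^{-y}\quad(y\ge1),\qquad F(z_\lambda-1)\le1-c.$$
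So $\log F$ increases by at least a positive absolute constant between $z_\lambda-1$ and $z_\lambda+C_2$, for a suitable absolute $C_2$. By concavity, $F(z_\lambda-1-y)\le e^{-c'y}$ for $y\ge0$, with an absolute $c'>0$. The two tail bounds show that $\mathsf EM=z_\lambda+O(1)$.

By Lemma 2.2 and Jensen's inequality,
$$\mathsf EM\le\gamma_\lambda\,\mathsf E\sup_{[0,1]}B_\lambda\le\mathsf EM+C.$$
Since $\gamma_\lambda^{-1}=\sqrt\lambda\,(1+O(\lambda))$, formula (1.7) follows from (2.3). $\Box$
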